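\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\dd}{\mathrm d}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}

\title[Sharp comparison of all eigenvalues]{Sharp comparison of all eigenvalues on K\"ahler and regular Sasakian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Laplace eigenvalue of a closed K\"ahler manifold with bisectional curvature at least one is bounded below by the corresponding eigenvalue of complex projective space. Equality at a single positive eigenvalue forces the Fubini--Study metric. This settles the K\"ahler form of the spectral comparison problem of Colding and Minicozzi in every dimension. For regular Sasakian manifolds with sectional curvature at least one, we obtain the comparison with the unit sphere itself, together with its rigidity.
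\end{abstract}

\maketitle

\section{Introduction}

A classical problem in comparison geometry is whether a positive lower curvature bound controls the whole spectrum as sharply as it controls the first eigenvalue. Let $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of the Laplacian on a closed connected manifold, repeated according to multiplicity. If the dimension is $d$ and $\Ric\geq(d-1)g$, then $\lambda_1\geq\lambda_1(S^d)$ by Lichnerowicz \cite{Lich}. Colding and Minicozzi \cite[p.~261]{CM} recorded as a long-standing problem whether $\lambda_i\geq\lambda_i(S^d)$ for all $i$; see also \cite[Conjecture~3]{Milman}. Lin, Wang and Xu \cite{LWX} proved this for $d=2$, where it also follows from the contracting transport maps of \cite{AHZ}. It fails for $d=3$ \cite{LWX} and for $d\geq4$ \cite{Aryan}. Aryan \cite{Aryan} therefore asked whether the comparison holds when the sectional curvature is at least one.

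We study this question on K\"ahler manifolds, where the model is complex projective space and the natural hypothesis is a bound on bisectional curvature, and on the Sasakian circle bundles over them. Let $(M,g,J)$ be a K\"ahler manifold of complex dimension $n$, and write $\langle X,Y\rangle=g(X,\bar Y)$ for vectors of type $(1,0)$. Following Li and Wang \cite{LW}, we say that the bisectional curvature is at least one if
\begin{equation}\label{eq:curvature}
R(X,\bar X,Y,\bar Y)\geq|X|^2|Y|^2+|\langle X,Y\rangle|^2
\end{equation}
for all such $X$ and $Y$. We give $\CP^n$ the Fubini--Study metric of holomorphic sectional curvature $2$, for which \eqref{eq:curvature} is an equality. Its distinct eigenvalues are $2k(k+n)$, $k\geq0$.

The bound \eqref{eq:curvature} gives sharp volume and diameter comparison with $\CP^n$ \cite{LW}. It also implies $\Ric\geq(n+1)g$, and hence $\lambda_1\geq2(n+1)$ by the K\"ahler version of Lichnerowicz's estimate. Tam and Yu \cite{TY} showed that under \eqref{eq:curvature} equality characterizes $\CP^n$. Rigidity and almost rigidity for the multiplicity of this eigenvalue under the Ricci bound alone were obtained in \cite{CWZ,Wang}. These spectral results concern the first positive eigenvalue of the model, which occupies the indices $1\leq i\leq n^2+2n$. To our knowledge, the comparison beyond this range was known only for $n=1$.

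\begin{maintheorem}\label{thm:kahler}
Let $M$ be a closed connected K\"ahler manifold of complex dimension $n\geq1$. If \eqref{eq:curvature} holds, then
\[
\lambda_i(M)\geq\lambda_i(\CP^n)\qquad\text{for every }i\geq1.
\]
Equality holds for some $i\geq1$ if and only if $M$ is holomorphically isometric to $\CP^n$. If $n=2$, the same comparison holds for the Hodge Laplacian on $p$-forms for every $p$, and equality at a positive eigenvalue again characterizes $\CP^2$.
\end{maintheorem}

The hypothesis cannot be replaced by the corresponding bound on Ricci curvature: the product $\CP^1\times\CP^1$, scaled so that $\Ric=3g$, has $\lambda_9=12$, whereas $\lambda_9(\CP^2)=16$. Nor is it enough to assume holomorphic sectional curvature at least $2$, since the optimal lower bound for $\lambda_1$ is then $4$ in every dimension \cite{FWY}.

We next return to the comparison with the sphere. A closed Sasakian manifold is called regular if its Reeb field generates a free circle action. Every K\"ahler metric of positive sectional curvature on $\CP^n$ is, after scaling, the quotient of a regular Sasakian metric with sectional curvature at least one. The following theorem thus applies to an infinite-dimensional family of metrics in every odd dimension at least three.

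\begin{maintheorem}\label{thm:sasaki}
Let $\Sigma$ be a closed connected regular Sasakian manifold of dimension $2n+1\geq3$ with sectional curvature at least one. Then
\[
\lambda_i(\Sigma)\geq\lambda_i(S^{2n+1})\qquad\text{for every }i\geq1.
\]
If equality holds for some $i\geq1$, then $\Sigma$ has constant curvature one. If in addition $\lambda_i(S^{2n+1})<\lambda_{i+1}(S^{2n+1})$, then $\Sigma$ is isometric to the unit sphere.
\end{maintheorem}

The last assertion is the form of rigidity proposed in \cite{CM}. The condition on $i$ is needed, since $\lambda_5(\mathbb{RP}^3)=\lambda_5(S^3)=8$. We do not settle Aryan's question for general Riemannian metrics. The rotationally symmetric case is treated in \cite{LWX}.

Our starting point is the method of Chow, Koh and Wu \cite{CKW} for the first eigenvalue on differential forms, which builds on Gallot and Meyer \cite{GM}. They split the gradient term of the Bochner formula into orthogonal components, apply the formula a second time to a derivative of the eigenform in the adjacent degree, and recover curvature information from equality on a dense set. We carry out these steps on the symmetric powers $S^jT^{1,0}M$. There the passage to the adjacent degree can be repeated indefinitely, and it can be applied to a whole spectral subspace. Each passage lowers the spectral threshold by one gap of the model spectrum and loses only the holomorphic sections of $S^jT^{1,0}M$. Since $M$ is biholomorphic to $\CP^n$ \cite{Mori,SY}, these losses are exactly the multiplicities of the model.

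For $n=1$, this recursion is the ladder argument of Lin, Wang and Xu \cite{LWX}. In higher dimensions it meets an obstruction. The $\bar\partial$-derivative of a symmetric tensor $u$ has a symmetric component $Pu$ and a second component $Bu$, and the second component enters the Bochner formula with the unfavorable sign. We overcome this by counting, in each degree, the eigenvalues of the quadratic form
\[
\|Pu\|^2+t\|Bu\|^2
\]
with a large weight $t$. The main point, Lemma~\ref{lem:gradient}, is that the commutation of $(0,1)$-derivatives reverses the sign and reproduces the same weight in the next degree.

Several other ingredients are familiar in complex geometry. The sign of the curvature term comes from the theorem of Demailly and Skoda \cite{DS} and its extension to symmetric powers \cite{Berndtsson,LSY}; we include the short computation. Iterated $\bar\partial$-derivatives with values in symmetric powers are the covariant Cauchy--Riemann operators of \cite{EP}, and the same bundles describe the Landau levels of high powers of a positive line bundle \cite{Charles}. Our argument also allows a line bundle. It gives a sharp comparison for the Dolbeault Laplacian on $\cO(m)$ for every $m\geq0$ (Proposition~\ref{prop:line-bundle}), from which we deduce both theorems.

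\section{The counting estimate and its equality case}

\subsection{The counting estimate}

Let $M$ be a closed connected K\"ahler manifold satisfying \eqref{eq:curvature}, with K\"ahler form $\omega=g(J\cdot,\cdot)$. Let $T=T^{1,0}M$, and let $e_1,\ldots,e_n$ be a local unitary frame of $T$. Hermitian products are linear in the first argument, and $\|\cdot\|$ is the $L^2$ norm. Our curvature conventions are
\[
R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]},\qquad R_{a\bar bc\bar d}=\langle R(e_a,\bar e_b)e_c,e_d\rangle,\qquad \Ric_{a\bar b}=\sum_cR_{a\bar bc\bar c}.
\]
Set
\[
R'_{a\bar bc\bar d}=R_{a\bar bc\bar d}-\delta_{ab}\delta_{cd}-\delta_{ad}\delta_{cb},\qquad \Ric'_{a\bar b}=\sum_cR'_{a\bar bc\bar c}=\Ric_{a\bar b}-(n+1)\delta_{ab}.
\]
Then \eqref{eq:curvature} says that $R'(X,\bar X,Y,\bar Y)\geq0$, and in particular $\Ric'\geq0$.

Throughout this section, $m\geq0$ is an integer and $L$ is a Hermitian holomorphic line bundle whose Chern curvature $\Theta_{a\bar b}=R^L(e_a,\bar e_b)$ satisfies
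\begin{equation}\label{eq:line-curvature}
\Theta'=\Theta-mg\geq0
\end{equation}
as a Hermitian form on $T$. We put
\[
E_j=S^jT\otimes L,\qquad \Lambda_j=j(j+n+m)\qquad(j\geq0),
\]
and give $E_j$ the metric and connection induced from $T^{\otimes j}\otimes L$. For a section $u$ of $T^{\otimes j}\otimes L$, define
\[
Du=\sum_ae_a\otimes\nabla_{\bar e_a}u.
\]
This is $\bar\partial u$ under the parallel identification $\Lambda^{0,1}\cong T$. On sections of $L$, the operator $\Box_L=D^*D$ is the Dolbeault Laplacian. On functions, $2D^*D$ is the nonnegative Laplace--Beltrami operator.

Let $\sigma$ denote symmetrization in all factors of $T$, and let $\tau$ interchange the first two factors. On $T\otimes E_j$, the map $\sigma$ is the orthogonal projection onto $E_{j+1}$. If $j\geq1$ and $U\in T\otimes E_j$, then $(j+1)\sigma U$ is the sum of $U$ and its images under the $j$ transpositions involving the first factor. These $j$ images have the same inner product with $U$, so
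\begin{equation}\label{eq:transposition}
(j+1)|\sigma U|^2=|U|^2+j\langle\tau U,U\rangle.
\end{equation}
For a section $u$ of $E_j$, we have the orthogonal decomposition
\begin{equation}\label{eq:decomposition}
Du=Pu+Bu,\qquad Pu=\sigma Du,\qquad Bu=(1-\sigma)Du.
\end{equation}
Here $Pu$ is a section of $E_{j+1}$, and $Bu=0$ when $j=0$.

\begin{lemma}\label{lem:integral}
Let $U=\sum_ae_a\otimes U_a$ be a smooth section of $T\otimes E_j$. Then
\[
\|D^*U\|^2=\int_M\langle\tau DU,DU\rangle+(n+m+j)\|U\|^2+(j+1)\|\sigma U\|^2+\int_M\cE(U),
\]
where $\cE(U)\geq0$ at every point. If $j=0$, then $\cE(U)=\sum_{a,b}(\Ric'_{a\bar b}+\Theta'_{a\bar b})\langle U_a,U_b\rangle$.
\end{lemma}

\begin{proof}
Write $\nabla_aU_c$ and $\nabla_{\bar a}U_c$ for the components of the covariant derivative of $U$, and similarly for second derivatives. Since $D^*U=-\sum_a\nabla_aU_a$, the Ricci identity and two integrations by parts give
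\[
\begin{aligned}
\|D^*U\|^2&=-\int_M\sum_{a,b}\langle\nabla_{\bar b}\nabla_aU_a,U_b\rangle\\
&=\int_M\sum_{a,b}\langle\nabla_{\bar b}U_a,\nabla_{\bar a}U_b\rangle+\int_M\sum_{a,b}\bigl\langle(R(e_a,\bar e_b)U)_a,U_b\bigr\rangle.
\end{aligned}
\]
The first integrand in the last line is $\langle\tau DU,DU\rangle$. To compute the second, fix a point and a unit vector of $L$ there, and let $U_{ai_1\cdots i_j}$ be the components of $U$. The curvature acts on the first factor, on $L$, and on the $j$ symmetric factors. By the K\"ahler symmetries of $R$, the second integrand is
\begin{equation}\label{eq:curvature-term}
\sum_{a,b}(\Ric_{a\bar b}+\Theta_{a\bar b})\langle U_a,U_b\rangle+j\sum_{a,b,c,d,I}R_{a\bar bc\bar d}\,U_{acI}\overline{U_{bdI}},
\end{equation}
where $I$ runs over $\{1,\ldots,n\}^{j-1}$ and the last sum is absent when $j=0$. Define $\cE(U)$ by the same expression with $R',\Ric',\Theta'$ in place of $R,\Ric,\Theta$. For $j\geq1$, \eqref{eq:transposition} shows that \eqref{eq:curvature-term} exceeds $\cE(U)$ by
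\[
(n+1+m)|U|^2+j\bigl(|U|^2+\langle\tau U,U\rangle\bigr)=(n+m+j)|U|^2+(j+1)|\sigma U|^2.
\]
The right side is also the correct difference for $j=0$, when $\sigma U=U$.

It remains to show that $\cE(U)\geq0$. Let $\gamma$ be the measure on $\mathbb C^n$ with density $\pi^{-n}e^{-|z|^2}$, and put $p_a(z)=\sum U_{ai_1\cdots i_j}z_{i_1}\cdots z_{i_j}$. The monomials are orthogonal in $L^2(\gamma)$ and $\int|z^\alpha|^2\,\dd\gamma=\alpha!$, so $\int p_a\overline{p_b}\,\dd\gamma=j!\,\langle U_a,U_b\rangle$. Gaussian integration by parts gives
\[
\begin{aligned}
\int\bar z_cz_d\,p_a\overline{p_b}\,\dd\gamma&=\delta_{cd}\int p_a\overline{p_b}\,\dd\gamma+\int\frac{\partial p_a}{\partial z_c}\,\overline{\frac{\partial p_b}{\partial z_d}}\,\dd\gamma\\
&=j!\Bigl(\delta_{cd}\langle U_a,U_b\rangle+j\sum_IU_{acI}\overline{U_{bdI}}\Bigr).
\end{aligned}
\]
Multiply by $R'_{a\bar bc\bar d}$ and sum. With $X(z)=\sum_ap_a(z)e_a$ and $Y(z)=\sum_c\bar z_ce_c$, we obtain
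\[
\cE(U)=\sum_{a,b}\Theta'_{a\bar b}\langle U_a,U_b\rangle+\frac1{j!}\int R'(X,\bar X,Y,\bar Y)\,\dd\gamma.
\]
Both terms are nonnegative, by \eqref{eq:line-curvature} and \eqref{eq:curvature}.
\end{proof}

The term $\langle\tau DU,DU\rangle$ has no sign for a general section $U$. We only need it for the sections in the next lemma.

\begin{lemma}\label{lem:gradient}
Let $t\geq1$, let $u$ be a smooth section of $E_j$, and set $U=Pu+tBu$. Then at every point
\[
\langle\tau DU,DU\rangle\geq|P(Pu)|^2+t\,|B(Pu)|^2.
\]
\end{lemma}

\begin{proof}
Consider the following elements of $T\otimes T\otimes E_j$:
\[
w=P(Pu),\qquad x=B(Pu),\qquad y=D(Bu).
\]
By \eqref{eq:decomposition} in degree $j+1$, the tensors $w$ and $x$ are orthogonal, lie in $T\otimes E_{j+1}$, and have sum $D(Pu)$. Since $\sigma$ is parallel and $\sigma Bu=0$, the tensor $y$ is orthogonal to $T\otimes E_{j+1}$. Thus $w,x,y$ are mutually orthogonal, and
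\[
D(Du)=w+x+y,\qquad DU=w+x+ty.
\]
The curvature of $E_j$ has type $(1,1)$, so $\nabla_{\bar a}\nabla_{\bar b}u=\nabla_{\bar b}\nabla_{\bar a}u$. Hence $D(Du)$ is fixed by $\tau$. So is the symmetric tensor $w$, and therefore
\begin{equation}\label{eq:commutation}
\tau x+\tau y=x+y.
\end{equation}

Set $\varepsilon=1/(j+1)$. Since $\sigma x=0$, the identity \eqref{eq:transposition} in degree $j+1$ gives $\langle\tau x,x\rangle=-\varepsilon|x|^2$. Take the inner product of \eqref{eq:commutation} with $x$ and then with $y$. As $\tau$ is self-adjoint, we find
\[
\langle\tau y,x\rangle=\langle\tau x,y\rangle=(1+\varepsilon)|x|^2,\qquad \langle\tau y,y\rangle=|y|^2-(1+\varepsilon)|x|^2.
\]
Because $\tau$ is an isometry, the first identity and Cauchy--Schwarz give $|y|\geq(1+\varepsilon)|x|$. The second then gives $\langle\tau y,y\rangle\geq0$. Consequently,
\[
\begin{aligned}
\langle\tau DU,DU\rangle&=|w|^2+\langle\tau x,x\rangle+2t\langle\tau y,x\rangle+t^2\langle\tau y,y\rangle\\
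&\geq|w|^2+\bigl(2t(1+\varepsilon)-\varepsilon\bigr)|x|^2\\
&\geq|w|^2+t|x|^2.
\end{aligned}
\]
\end{proof}

For $t\geq1$ and smooth sections $u$ of $E_j$, define
\[
\cL_ju=D^*(Pu+tBu),\qquad Q_j(u)=\int_M\langle\cL_ju,u\rangle=\|Pu\|^2+t\|Bu\|^2.
\]
The operator $\cL_j=D^*(\sigma+t(1-\sigma))D$ is formally self-adjoint. It is elliptic, because its principal symbol is bounded below by that of $D^*D$. It therefore has discrete nonnegative spectrum and an orthonormal basis of smooth eigensections. Its kernel is the space $H^0(E_j)$ of holomorphic sections, and $\cL_0=\Box_L$ for every $t$.

Apply Lemmas~\ref{lem:integral} and~\ref{lem:gradient} to $U=Pu+tBu$. We have $\sigma U=Pu$ and $|U|^2=|Pu|^2+t^2|Bu|^2$. Since $n+m+j\geq1$ and $n+m+2j+1=\Lambda_{j+1}-\Lambda_j$, this gives
\begin{equation}\label{eq:adjacent}
\|\cL_ju\|^2\geq Q_{j+1}(Pu)+(\Lambda_{j+1}-\Lambda_j)\|Pu\|^2+t^2\|Bu\|^2+\int_M\cE(U).
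\end{equation}
Let $N(\cL_j,\lambda)$ be the number of eigenvalues of $\cL_j$ strictly less than $\lambda$, counted with multiplicity.

\begin{proposition}\label{prop:counting}
Let $k\geq1$ and take $t=\Lambda_k$. Then, for $0\leq j\leq k$,
\[
N(\cL_j,\Lambda_k-\Lambda_j)\leq\sum_{l=j}^{k-1}\dim H^0(E_l).
\]
In particular, $\Box_L$ has at most $\sum_{l=0}^{k-1}\dim H^0(E_l)$ eigenvalues in $[0,\Lambda_k)$.
\end{proposition}

\begin{proof}
We use downward induction on $j$. Both sides vanish for $j=k$. Let $j<k$ and set $\lambda=\Lambda_k-\Lambda_j$, so that $0<\lambda\leq t$. Let $F$ be the span of the eigensections of $\cL_j$ with eigenvalues in $(0,\lambda)$. Every nonzero $u\in F$ satisfies
\[
\|\cL_ju\|^2<\lambda\,Q_j(u)\leq\lambda\|Pu\|^2+t^2\|Bu\|^2.
\]
Comparing this with \eqref{eq:adjacent} and using $\cE\geq0$, we obtain
\[
Q_{j+1}(Pu)<(\Lambda_k-\Lambda_{j+1})\|Pu\|^2.
\]
The inequality is strict, so $P$ is injective on $F$. The min--max principle, applied to the space $PF$, gives $\dim F\leq N(\cL_{j+1},\Lambda_k-\Lambda_{j+1})$. Hence
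\[
N(\cL_j,\Lambda_k-\Lambda_j)=\dim H^0(E_j)+\dim F\leq\dim H^0(E_j)+N(\cL_{j+1},\Lambda_k-\Lambda_{j+1}),
\]
which completes the induction.
\end{proof}

\subsection{Equality in the counting estimate}

By the theorem of Mori \cite{Mori} and Siu and Yau \cite{SY}, a closed connected K\"ahler manifold with positive bisectional curvature is biholomorphic to $\CP^n$. This applies to $M$ by \eqref{eq:curvature}. In particular, $M$ is simply connected and $H^2(M;\mathbb R)=\mathbb R[\omega]$. The use of this cohomological fact in the next lemma parallels the treatment of the first eigenvalue in \cite[Theorem~3.1]{TY}.

\begin{lemma}\label{lem:curvature-equality}
If the Hermitian form $\Ric'+\Theta'$ has a nontrivial kernel at each point of a dense subset of $M$, then $\Ric'=\Theta'=0$. If $\Ric'=0$, then $M$ is holomorphically isometric to $\CP^n$.
\end{lemma}

\begin{proof}
Let $\rho$ be the real $(1,1)$-form associated with $\Ric'+\Theta'$. It is a linear combination, with constant coefficients, of the Ricci form, the curvature form of $L$, and $\omega$. Hence it is closed, and $[\rho]=s[\omega]$ for some $s\in\mathbb R$. By hypothesis and continuity, $\rho^n=0$ on $M$. Thus $s^n\int_M\omega^n=0$, so $s=0$ and
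\[
\int_M\tr(\Ric'+\Theta')\,\omega^n=n\int_M\rho\wedge\omega^{n-1}=0.
\]
Since $\Ric'$ and $\Theta'$ are nonnegative, both vanish.

Suppose that $\Ric'=0$. In any unitary frame, $\Ric'(X,\bar X)$ is the sum of the nonnegative numbers $R'(X,\bar X,e_c,\bar e_c)$. Hence $R'(X,\bar X,Y,\bar Y)=0$ for all $X$ and $Y$. Thus $M$ has constant holomorphic sectional curvature $2$. Being complete and simply connected, it is holomorphically isometric to $\CP^n$.
\end{proof}

\begin{proposition}\label{prop:equality}
Let $k\geq1$, and suppose that $\Box_L$ has more than $\sum_{l=0}^{k-1}\dim H^0(E_l)$ eigenvalues in $[0,\Lambda_k]$. Then $M$ is holomorphically isometric to $\CP^n$, and $\Theta=mg$.
\end{proposition}

\begin{proof}
Take $t=\Lambda_k$, and let $F$ be the span of the eigensections of $\Box_L$ with eigenvalues in $(0,\Lambda_k]$. The hypothesis and Proposition~\ref{prop:counting} with $j=1$ give
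\[
\dim F>\sum_{l=1}^{k-1}\dim H^0(E_l)\geq N(\cL_1,\Lambda_k-\Lambda_1).
\]
We can therefore choose a nonzero $u\in F$ such that $Du=Pu$ is orthogonal to all eigensections of $\cL_1$ with eigenvalue less than $\Lambda_k-\Lambda_1$. Then $Q_1(Du)\geq(\Lambda_k-\Lambda_1)\|Du\|^2$, and \eqref{eq:adjacent} with $j=0$ gives
\[
\Lambda_k\|Du\|^2\geq\|\Box_Lu\|^2\geq\Lambda_k\|Du\|^2+\int_M\cE(Du)\geq\Lambda_k\|Du\|^2.
\]
Equality holds throughout. Equality in the first inequality means that $\Box_Lu=\Lambda_ku$, and equality in the last that $\cE(Du)=0$ on $M$.

Suppose that $Du$ were zero on a nonempty open set. Then $u=\Lambda_k^{-1}D^*Du$ would be zero on that set. In a local trivialization, the equation $\Box_Lu=\Lambda_ku$ has the same principal part as the Laplace equation, so Aronszajn's unique continuation theorem \cite{Aronszajn} would give $u=0$ on $M$. Hence $Du\ne0$ on a dense set. At each point of this set, the formula for $\cE$ in Lemma~\ref{lem:integral} shows that the nonnegative form $\Ric'+\Theta'$ has a nontrivial kernel. Lemma~\ref{lem:curvature-equality} completes the proof.
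\end{proof}

\section{Comparison on K\"ahler manifolds}

We write $\lambda_0(A)\leq\lambda_1(A)\leq\cdots$ for the eigenvalues of an operator $A$. Let $\Box^{\mathrm{FS}}_m$ be the Dolbeault Laplacian of $\cO(m)\to\CP^n$ with its standard metric, for which $\Theta=mg$. Set
\[
\nu_0=0,\qquad \nu_k=\binom{n+k-1}{n}\binom{n+m+k-1}{n}\quad(k\geq1).
\]
We recall the spectrum of $\Box^{\mathrm{FS}}_m$. Sections of $\cO(m)$ are the functions on $S^{2n+1}$ of weight $m$ for the Hopf action, and on these the Laplacian of the sphere equals $4\Box^{\mathrm{FS}}_m+m(m+2n)$; see \eqref{eq:fourier} below. They decompose into harmonic polynomials of bidegree $(k+m,k)$, $k\geq0$. Such polynomials form a space of dimension $\nu_{k+1}-\nu_k$ and have eigenvalue $(2k+m)(2k+m+2n)=4\Lambda_k+m(m+2n)$ on the sphere. Thus
\begin{equation}\label{eq:model}
\lambda_i(\Box^{\mathrm{FS}}_m)=\Lambda_k\qquad\text{for }\nu_k\leq i<\nu_{k+1}.
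\end{equation}

\begin{proposition}\label{prop:line-bundle}
Under the hypotheses of Theorem~\ref{thm:kahler}, identify $M$ biholomorphically with $\CP^n$. Let $m\geq0$, and let $L\cong\cO(m)$ carry a Hermitian metric with $\Theta\geq mg$. Then
\[
\lambda_i(\Box_L)\geq\lambda_i(\Box^{\mathrm{FS}}_m)\qquad\text{for every }i\geq0.
\]
If equality holds at a positive eigenvalue, then $M$ is holomorphically isometric to $\CP^n$ and $\Theta=mg$.
\end{proposition}

\begin{proof}
Let $V=\mathbb C^{n+1}$. For $j\geq1$, the Euler sequence $0\to\cO\to V\otimes\cO(1)\to T\to0$ induces the exact sequence
\[
0\longrightarrow S^{j-1}V\otimes\cO(j-1+m)\longrightarrow S^jV\otimes\cO(j+m)\longrightarrow E_j\longrightarrow0.
\]
Since $H^1(\CP^n,\cO(j-1+m))=0$, we obtain $\dim H^0(E_j)=\nu_{j+1}-\nu_j$. This also holds for $j=0$, so
\[
\sum_{j=0}^{k-1}\dim H^0(E_j)=\nu_k.
\]
Given $i$, choose $k$ with $\nu_k\leq i<\nu_{k+1}$. If $k=0$, the model eigenvalue is zero and there is nothing to prove. If $k\geq1$, Proposition~\ref{prop:counting} shows that $\Box_L$ has at most $\nu_k\leq i$ eigenvalues below $\Lambda_k$. Hence $\lambda_i(\Box_L)\geq\Lambda_k$, which is the assertion by \eqref{eq:model}. If equality holds, then $\Box_L$ has at least $i+1>\nu_k$ eigenvalues in $[0,\Lambda_k]$, and Proposition~\ref{prop:equality} applies.
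\end{proof}

To combine several spectra we use the following observation. Suppose that one list of nonnegative eigenvalues is mapped injectively into another, and that the image of each entry is at most that entry. Then $\lambda_i$ of the first list is at least $\lambda_i$ of the second. If every positive entry is strictly larger than its image, the inequality is strict whenever its left side is positive. Both statements follow by considering the images of the first $i+1$ entries.

\begin{proof}[Proof of Theorem~\ref{thm:kahler}]
The assertions for functions are Proposition~\ref{prop:line-bundle} for the trivial bundle with its flat metric and $m=0$.

Suppose now that $n=2$. It suffices to prove strict inequality at every positive eigenvalue on $p$-forms when $M$ is not holomorphically isometric to $\CP^2$. By Lemma~\ref{lem:curvature-equality}, the nonnegative function $\tr\Ric'$ is then positive on a nonempty open set.

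We first consider $(2,0)$-forms. On sections of the canonical bundle $K$, the Hodge Laplacian is $2\bar\partial^*\bar\partial=-2\sum_a\nabla_a\nabla_{\bar a}$. Complex conjugation and the parallel isometry $\bar K\cong K^{-1}$ transform it into
\[
-2\sum_a\nabla_{\bar a}\nabla_a=2\Bigl(\Box_{K^{-1}}+\sum_a\Ric_{a\bar a}\Bigr)=2\bigl(\Box_{K^{-1}}+\tr\Ric'\bigr)+12.
\]
The bundle $K^{-1}\cong\cO(3)$ has curvature $\Ric\geq3g$. Proposition~\ref{prop:line-bundle} and the min--max principle give
\[
\lambda_i\bigl(\Box_{K^{-1}}+\tr\Ric'\bigr)>\lambda_i(\Box^{\mathrm{FS}}_3)
\]
whenever the right side is positive. The inequality also holds when the right side is zero, because a section in the kernel of $\Box_{K^{-1}}+\tr\Ric'$ is holomorphic and vanishes on an open set, and is therefore zero. Thus every eigenvalue on $(2,0)$-forms is strictly larger than the corresponding eigenvalue of $\CP^2$.

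On any closed K\"ahler surface, let $a$ and $b$ be the multiplicities of a number $\lambda>0$ as an eigenvalue on functions and on $(2,0)$-forms. The Dolbeault and de Rham complexes are exact on the $\lambda$-eigenspaces. By conjugation, the multiplicity on $(0,2)$-forms is $b$, so it is $a+b$ on $(0,1)$-forms and on $(1,0)$-forms. The Hodge star and the de Rham complex then show that the multiplicities in degrees $0,1,2,3,4$ are
\[
a,\qquad 2a+2b,\qquad 2a+4b,\qquad 2a+2b,\qquad a.
\]
Hence the positive spectrum in each degree is a union of fixed numbers of copies of the two spectra already compared. The multiplicities of zero are the Betti numbers, which are the same for $M$ and $\CP^2$. The observation above gives the required strict inequalities.
\end{proof}

\section{Comparison on regular Sasakian manifolds}

Let $(\Sigma,h)$ be as in Theorem~\ref{thm:sasaki}, with unit Reeb field $\xi$ and contact form $\eta=h(\xi,\cdot)$. We use the following standard facts \cite{BG}. The quotient of $\Sigma$ by the Reeb flow is a closed K\"ahler manifold $(M,g_0,J)$ of complex dimension $n$. The projection $\pi$ is a Riemannian submersion whose fibers are geodesics of a common length $\ell$, and $\dd\eta=2\pi^*g_0(J\cdot,\cdot)$. The curvature tensor of $h$ agrees with the tensor of constant curvature one whenever one argument is $\xi$. For $g_0$-orthonormal vectors $x,y$ with horizontal lifts $\tilde x,\tilde y$, O'Neill's formula reads
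\begin{equation}\label{eq:oneill}
\sec_{g_0}(x,y)=\sec_h(\tilde x,\tilde y)+3g_0(Jx,y)^2.
\end{equation}

We equip $M$ with the metric $g=2g_0$, so that $\dd\eta=\pi^*\omega$, and put $\beta=2\pi/\ell$. A complex function $f$ on $\Sigma$ has weight $q\in\mathbb Z$ if $\xi f=\sqrt{-1}\,\beta qf$. The functions of weight $q$ are the sections of $L^q$, where $L\to M$ is a Hermitian line bundle with connection $\nabla_Xf=\tilde Xf$. The Laplacian $\Delta_\Sigma$ preserves the decomposition of $L^2(\Sigma)$ into weights.

\begin{lemma}\label{lem:quotient}
The metric $g$ satisfies \eqref{eq:curvature}. The bundle $L$ is holomorphic with $\Theta=\beta g$, and $L\cong\cO(r)$ for an integer $r$ with $1\leq r\leq\beta$. If $r=\beta$, then $M$ is holomorphically isometric to $\CP^n$. On functions of weight $q$,
\begin{equation}\label{eq:fourier}
\Delta_\Sigma=4\Box_{L^q}+\beta q(\beta q+2n).
\end{equation}
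\end{lemma}

\begin{proof}
Let $A$ be the difference between the curvature tensor of $g_0$ and the algebraic curvature tensor of constant holomorphic sectional curvature $4$. The latter has sectional curvatures $1+3g_0(Jx,y)^2$, so $A$ has nonnegative sectional curvature by \eqref{eq:oneill}. Since $A$ has the K\"ahler symmetries, the first Bianchi identity gives
\[
A(x,Jx,Jy,y)=A(x,y,y,x)+A(x,Jy,Jy,x)\geq0.
\]
For the rescaled metric $g=2g_0$, this is \eqref{eq:curvature}.

For a function $f$ of weight one,
\[
R^L(X,Y)f=\eta([\tilde X,\tilde Y])\,\xi f=-\sqrt{-1}\,\beta\,\omega(X,Y)f.
\]
This form has type $(1,1)$, so $\nabla$ is the Chern connection of a holomorphic structure on $L$, and $\Theta=\beta g$. As $M$ is biholomorphic to $\CP^n$ and $L$ is positive, $L\cong\cO(r)$ with $r\geq1$. Therefore
\[
2\pi c_1(M)=\frac{n+1}{r}\,2\pi c_1(L)=(n+1)\frac\beta r\,[\omega],
\]
and the mean value of $\tr\Ric'$ is $n(n+1)(\beta/r-1)$. Since $\Ric'\geq0$, we have $\beta\geq r$. If $\beta=r$, then $\Ric'=0$ and Lemma~\ref{lem:curvature-equality} applies.

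Finally, because the fibers are geodesics, $\Delta_\Sigma$ acts on functions of weight $q$ as the sum of $-\xi^2=\beta^2q^2$ and the connection Laplacian of $L^q$ with respect to $g_0$. In a $g$-unitary frame, this connection Laplacian is
\[
-2\sum_a(\nabla_a\nabla_{\bar a}+\nabla_{\bar a}\nabla_a)=4\Box_{L^q}+2\sum_aR^{L^q}(e_a,\bar e_a)=4\Box_{L^q}+2n\beta q.
\]
This proves \eqref{eq:fourier}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sasaki}]
Let $\lambda_{q,0}(\Sigma)\leq\lambda_{q,1}(\Sigma)\leq\cdots$ be the eigenvalues of $\Delta_\Sigma$ on functions of weight $q$. We use the same notation for the unit sphere with its Hopf action, for which $\beta=r=1$. If $q\geq0$, the bundle $L^q\cong\cO(rq)$ has curvature $\beta q\,g\geq rq\,g$. Proposition~\ref{prop:line-bundle} with $m=rq$ and \eqref{eq:fourier} give
\begin{equation}\label{eq:weights}
\begin{aligned}
\lambda_{q,l}(\Sigma)&=4\lambda_l(\Box_{L^q})+\beta q(\beta q+2n)\\
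&\geq4\lambda_l(\Box^{\mathrm{FS}}_{rq})+rq(rq+2n)=\lambda_{rq,l}(S^{2n+1}).
\end{aligned}
\end{equation}
Complex conjugation exchanges the weights $q$ and $-q$, so $\lambda_{q,l}(\Sigma)\geq\lambda_{rq,l}(S^{2n+1})$ for all $q\in\mathbb Z$. The map $(q,l)\mapsto(rq,l)$ is injective, and the observation following Proposition~\ref{prop:line-bundle} gives $\lambda_i(\Sigma)\geq\lambda_i(S^{2n+1})$ for every $i$.

Suppose that $M$ is not holomorphically isometric to $\CP^n$. Then $\beta>r$ by Lemma~\ref{lem:quotient}, so the comparison \eqref{eq:weights} is strict for $q\ne0$. For $q=0$ and $l\geq1$ it is strict by Theorem~\ref{thm:kahler}. Hence $\lambda_i(\Sigma)>\lambda_i(S^{2n+1})$ for every $i\geq1$. Equality for some $i\geq1$ therefore implies that $g_0$ has constant holomorphic sectional curvature $4$. By \eqref{eq:oneill}, all horizontal planes have curvature one. The components of the curvature tensor involving $\xi$ are already those of the unit sphere, so $\Sigma$ has constant curvature one.

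Suppose in addition that $\lambda_i(S^{2n+1})<\lambda_{i+1}(S^{2n+1})$. The sphere then has exactly $i+1$ eigenvalues not exceeding $\lambda_i(\Sigma)$. The injection $(q,l)\mapsto(rq,l)$ must map the first $i+1$ eigenvalues of $\Sigma$ onto them. Since $i\geq1$, they include the eigenvalue $\lambda_{1,0}(S^{2n+1})=2n+1$ of the complex linear functions, which have weight one. Hence $r=1$. The Euler class of the circle bundle $\Sigma\to\CP^n$ is thus a generator, and $\Sigma$ is simply connected. It follows that $\Sigma$ is isometric to the unit sphere.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aronszajn} N.~Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. (9) \textbf{36} (1957), 235--249.

\bibitem{Aryan} S.~Aryan, \emph{Spectral obstructions to contracting transport maps on curved spaces}, arXiv:2605.24705.

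\bibitem{AHZ} S.~Aryan, B.-X.~Han and Z.-N.~Zhu, \emph{Contracting transport maps on Riemannian manifolds}, arXiv:2607.27711.

\bibitem{Berndtsson} B.~Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. (2) \textbf{169} (2009), 531--560.

\bibitem{BG} C.~P.~Boyer and K.~Galicki, \emph{Sasakian geometry}, Oxford University Press, Oxford, 2008.

\bibitem{Charles} L.~Charles, \emph{On the spectrum of non degenerate magnetic Laplacian}, arXiv:2109.05508.

\bibitem{CKW} T.-K.~A.~Chow, J.~Koh and S.~Y.~Wu, \emph{Rigidity in sharp eigenvalue estimates for differential forms}, arXiv:2610.41297.

\bibitem{CWZ} J.~Chu, F.~Wang and K.~Zhang, \emph{The rigidity of eigenvalues on K\"ahler manifolds with positive Ricci lower bound}, arXiv:2401.15830.

\bibitem{CM} T.~H.~Colding and W.~P.~Minicozzi II, \emph{Weyl type bounds for harmonic functions}, Invent. Math. \textbf{131} (1998), 257--298.

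\bibitem{DS} J.-P.~Demailly and H.~Skoda, \emph{Relations entre les notions de positivit\'es de P.~A.~Griffiths et de S.~Nakano pour les fibr\'es vectoriels}, Lecture Notes in Math., vol.~822, Springer, Berlin, 1980, 304--309.

\bibitem{EP} M.~Engli\v s and J.~Peetre, \emph{Covariant Cauchy--Riemann operators and higher Laplacians on K\"ahler manifolds}, J. Reine Angew. Math. \textbf{478} (1996), 17--56.

\bibitem{FWY} J.~Fan, M.~Wang and X.~Yang, \emph{Optimal first eigenvalue estimates for positive holomorphic sectional curvature}, arXiv:2611.30482.

\bibitem{GM} S.~Gallot and D.~Meyer, \emph{Op\'erateur de courbure et laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne}, J. Math. Pures Appl. (9) \textbf{54} (1975), 259--284.

\bibitem{LW} P.~Li and J.~Wang, \emph{Comparison theorem for K\"ahler manifolds and positivity of spectrum}, J. Differential Geom. \textbf{69} (2005), 43--74.

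\bibitem{Lich} A.~Lichnerowicz, \emph{G\'eom\'etrie des groupes de transformations}, Dunod, Paris, 1958.

\bibitem{LWX} S.~Lin, H.~Wang and G.~Xu, \emph{Eigenvalues on spheres}, arXiv:2607.11544.

\bibitem{LSY} K.~Liu, X.~Sun and X.~Yang, \emph{Positivity and vanishing theorems for ample vector bundles}, J. Algebraic Geom. \textbf{22} (2013), 303--331.

\bibitem{Milman} E.~Milman, \emph{Spectral estimates, contractions and hypercontractivity}, J. Spectr. Theory \textbf{8} (2018), 669--714.

\bibitem{Mori} S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. (2) \textbf{110} (1979), 593--606.

\bibitem{SY} Y.-T.~Siu and S.-T.~Yau, \emph{Compact K\"ahler manifolds of positive bisectional curvature}, Invent. Math. \textbf{59} (1980), 189--204.

\bibitem{TY} L.-F.~Tam and C.~Yu, \emph{Some comparison theorems for K\"ahler manifolds}, Manuscripta Math. \textbf{137} (2012), 483--495; arXiv:1007.1498.

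\bibitem{Wang} H.~Wang, \emph{Spectral almost rigidity on K\"ahler manifolds with positive Ricci lower bound}, arXiv:2609.12525.

\end{thebibliography}

\end{document}
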